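\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=(\arabic*),leftmargin=2.3em}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\an}{\mathrm{an}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\epsilon}

\title{The Dirichlet problem for the non-Archimedean\\ Monge--Amp\`ere equation}
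\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Dirichlet problem for the Monge--Amp\`ere equation on hyperconvex domains in smooth Stein Berkovich spaces, in every dimension and over every complete non-Archimedean field. The right-hand side may be any finite measure satisfying a Dini condition, which is sharp for radial measures and covers both measures on skeleta and $L^p$ densities over local fields. On strictly pseudoconvex domains all continuous boundary values are allowed, as in the theorem of Bedford and Taylor.
\end{abstract}

\section{Introduction}

\subsection{The Dirichlet problem}

Let $K$ be a complete non-Archimedean field, possibly trivially valued. Fix $R_1,\dots,R_N>0$ and put $|z|\coloneqq\max_i|z_i|/R_i$ on $\A^{N,\an}$. Let $X$ be a smooth closed analytic subspace of the open polydisc $\{|z|<1\}$, of pure dimension $n\ge1$, and let $\Omega\Subset X$ be open and nonempty. Every relatively compact open subset of a smooth affine variety, or of a smooth Stein space, arises in this way.

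A continuous function is \emph{plurisubharmonic} (psh) if it is locally a uniform limit of convex piecewise linear functions (Definition~\ref{def:psh}). Chambert-Loir and Ducros \cite{CLD} attach to such a function $u$ a positive Radon measure $\MA(u)=(dd^cu)^n$. Let $\cP(\ol\Omega)$ be the set of continuous functions on $\ol\Omega$ that are psh on $\Omega$. Given a measure $\mu$ on $\Omega$ and $g\in C^0(\partial\Omega)$, the \emph{Dirichlet problem} is to find $u$ with
\begin{equation}\label{eq:DP}
 u\in\cP(\ol\Omega),\qquad \MA(u)=\mu\ \text{ on }\Omega,\qquad u=g\ \text{ on }\partial\Omega .
\end{equation}
Over $\mathbf C$ it was solved by Bedford and Taylor \cite{BT}, whose theorem is the basis of pluripotential theory. Over non-Archimedean fields it is understood on curves by the work of Thuillier \cite{Thu}. In dimension $n\ge2$ it has, to our knowledge, remained open over every $K$, even for $\mu=0$, apart from data that reduce to the real Monge--Amp\`ere equation.

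We solve it in all dimensions. Call $\Omega$ \emph{hyperconvex} if some $\rho\in\cP(\ol\Omega)$ is negative on $\Omega$ and zero on $\partial\Omega$. Open polydiscs and open analytic polyhedra are examples. For $x\in X$ and $0<r<1$, let $B(x,r)$ be the set of $y\in X$ for which there are a complete extension $F/K$ and points $a,b\in X(F)$ over $x,y$ with $|a-b|\le r$. Let $\cK$ be the set of psh functions on $\Omega$ with values in $[-1,0]$, extended by $0$ to $X$. The \emph{modulus} of a finite measure $\mu$ on $\Omega$ is
\[
 \omega_\mu(r)\coloneqq\sup_{u\in\cK}\int_\Omega\Bigl(\sup_{B(x,r)}u-u(x)\Bigr)\,d\mu(x).
\]

\begin{maintheorem}\label{thm:main}
Let $\Omega$ be hyperconvex, and let $g$ be the restriction to $\partial\Omega$ of a function in $\cP(\ol\Omega)$. Let $\mu$ be a finite Radon measure on $\Omega$ such that
\begin{equation}\label{eq:Dini}
 I(\mu)\coloneqq\int_0^1\omega_\mu(r)^{1/n}\,\frac{dr}r<\infty .
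\end{equation}
Then \eqref{eq:DP} has a unique solution $u_\mu$. Moreover $0\le u_0-u_\mu\le C_nI(\mu)$, where $C_n$ depends only on $n$.
\end{maintheorem}

Nothing is assumed about the characteristic or the value group of $K$. The hypothesis on $g$ is clearly necessary. Hyperconvexity is necessary when $\Omega$ is connected, and \eqref{eq:Dini} is necessary for radial measures on a polydisc (Section~\ref{sec:sharp}). We do not claim that \eqref{eq:Dini} is necessary for every measure.

Call $\Omega$ \emph{strictly pseudoconvex} if $\rho$ can be chosen so that the functions $f\in C^0(\ol\Omega)$ with $f+A\rho$ psh for some $A>0$ are dense. Such domains are abundant when $K$ has a countable dense subfield, as $\Q_p$ and $\mathbf C_p$ do. A \emph{skeleton} is a finite union of compact sets, each of which is sent to monomial points by a morphism from an open neighbourhood to $\mathbf G_m^{n,\an}$. For instance, finite sets of divisorial points are skeleta.

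\begin{corollary}\label{cor:main}
Let $\Omega$ be strictly pseudoconvex. Then \eqref{eq:DP} has a unique solution for every $g\in C^0(\partial\Omega)$ and every $\mu$ with $I(\mu)<\infty$. The following measures satisfy $I(\mu)<\infty$ on any $\Omega$:
\begin{enumerate}
\item finite Radon measures carried by a skeleton in $\Omega$;
\item when $K$ is a local field, the measures $f\,|\alpha|$ on $X(K)$, where $\alpha$ is an analytic $n$-form on $X$, $p>1$, and $0\le f\in L^p(|\alpha|)$ has compact support in $\Omega\cap X(K)$.
\end{enumerate}
\end{corollary}

\subsection{Proof strategy}

We use the Perron method. Its main difficulty is the continuity of envelopes of psh functions, which is usually obtained from multiplier or test ideals on regular models. Such models are not available over a general field.

We work instead with \emph{$r$-thick} points, those with $B(x,r)=\{x\}$. At such a point the difference of two psh functions is controlled by a Monge--Amp\`ere mass, with a constant depending only on $r$ (Lemma~\ref{lem:Alex}). An energy argument then shows that bounded increasing families of psh functions converge uniformly on the $r$-thick points of a compact set (Theorem~\ref{thm:uniform}). Translation by a generic vector of length $r$ makes every point thick and preserves plurisubharmonicity (Proposition~\ref{prop:sigma}). These two facts give the continuity of Perron envelopes, and the solution for measures carried by finitely many thick points (Theorem~\ref{thm:atomic}).

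Weak convergence of measures does not force uniform convergence of solutions. We therefore approximate measures on thick points by atomic ones uniformly against the whole of $\cK$ (Lemma~\ref{lem:approx}). Finally, we push a general measure to thick points by the generic translation. Condition \eqref{eq:Dini} gives a uniform estimate that allows us to pass to the limit (Lemma~\ref{lem:Linfty}).

\subsection{Related work}

On smooth projective varieties, the equation was solved by Boucksom--Favre--Jonsson over discretely valued fields of residue characteristic zero \cite{BFJ,BGJKM}; for trivially valued fields see \cite{BJ}. The envelope theorems behind these results have been extended by Wu \cite{Wu} and Fang--Han--Xia \cite{FHX}, and, assuming resolution of singularities, in \cite{GJKM,FGK}. Wu also defines $\MA$ for locally bounded psh functions and proves a domination principle on projective varieties. The relation with the real equation is studied in \cite{Vil,BGJK}. We use none of these existence or envelope theorems. Our main external input is the differentiability of volumes due to Boucksom--Gubler--Martin \cite{BGM}. The gluing on a compactification in Lemma~\ref{lem:extension} and the series in Section~\ref{sec:strict} are variants of constructions in \cite{Wu,FHX}.

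Several steps have classical models. These are the comparison principle of \cite{BT}, Walsh's translation argument \cite{Wal}, Alexandrov's maximum principle and treatment of atomic measures \cite{Ale}, and Ko{\l}odziej's iteration \cite{Kol}, which we run with an auxiliary equation as in \cite{GPT}. The complex Dirichlet problem on hyperconvex domains is due to B{\l}ocki \cite{Blo}. Conditions on a measure viewed as a functional on psh functions appear in \cite{DN,Ngu}.

\subsection{Conventions}

Analytic spaces are those of Berkovich \cite{Ber90,Ber93}, and smooth spaces have no boundary. Unless they are called signed, measures are positive and Radon. \emph{All psh functions in this paper are continuous.} We use additive notation for line bundles and metrics.

\section{Preliminaries}

\subsection{Psh functions and semipositive metrics}

Consider functions of the form
\begin{equation}\label{eq:FS}
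 \max\{c_0,\ a_1\log|f_1|+c_1,\ \dots,\ a_k\log|f_k|+c_k\},\qquad a_j\in\Q_{>0},\ c_j\in\R .
\end{equation}

\begin{definition}\label{def:psh}
A function on an analytic space without boundary is \emph{convex PL} if it is locally of the form \eqref{eq:FS} with $f_j$ analytic. It is \emph{psh} if every point has a neighbourhood on which it is a uniform limit of convex PL functions.
\end{definition}

Psh functions are stable under sums, finite maxima, positive multiples, pullbacks and extension of scalars. We call \eqref{eq:FS} a \emph{Fubini--Study} (FS) function on an affine scheme if the $f_j$ are regular, and an FS function on $X$ if they are polynomials in $z$. Differences of FS functions form a $\Q$-vector lattice that contains the constants and separates points. They are therefore dense in $C^0(S)$ for every compact $S\subseteq X$.

Let $L$ be an ample line bundle on a geometrically reduced projective $K$-scheme $Z$. An \emph{FS metric} on $L$ has the form $m^{-1}\max_j\{\log|s_j|+c_j\}$, where the $s_j\in H^0(Z,mL)$ have no common zero. A metric is \emph{semipositive} if it is a uniform limit of FS metrics. The \emph{potentials} of a metric $\phi$ are the functions $-\log|s|_\phi$, with $s$ a local frame.

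\begin{proposition}\label{prop:localglobal}
A metric $\phi$ on $L$ with psh potentials is semipositive.
\end{proposition}

\begin{proof}
Suppose first that the potentials are convex PL. Extend scalars to an algebraically closed complete field with value group $\R_{>0}$. Then $\phi$ becomes a model metric \cite[\S2]{GM}. Nefness of a model metric is a local condition on $Z^{\an}$, is preserved by maxima, and holds where a potential is a rational multiple of $\log|f|$ with $f$ invertible \cite[\S3]{GM}. Hence $\phi$ comes from a nef model over the extension. It is then semipositive over $K$ by \cite[Theorems~7.8 and~7.32]{BE}.

In general we use Richberg's gluing \cite{Ric}. Cover $Z^{\an}$ by finitely many compact sets $S_i$, with open neighbourhoods $V_i$ such that $\phi$ is a uniform limit near $\ol V_i$ of metrics with convex PL potentials. By Stone--Weierstrass, there are FS metrics $\alpha_i,\beta_i$ and $b_i\in\Q_{>0}$ such that $\chi_i\coloneqq b_i(\alpha_i-\beta_i)$ is positive on $S_i$ and less than $-1$ on $\partial V_i$. For rational $\eps>0$, choose approximants $\phi_i$ with $|\phi_i-\phi|<\eps$ near $\ol V_i$. At each point $x$, let $\phi'$ be the maximum of the $\phi_i+2\eps\chi_i$ with $x\in V_i$. Then $\phi'>\phi-\eps$, so the $i$-th term does not contribute near $\partial V_i$. Thus
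\[
 \Bigl(1+2\eps\sum_ib_i\Bigr)^{-1}\Bigl(\phi'+2\eps\sum_ib_i\beta_i\Bigr)
\]
is a metric on $L$ with convex PL potentials. It tends uniformly to $\phi$ as $\eps\to0$.
\end{proof}

\subsection{Algebraic charts}

Let $U$ be a smooth analytic space of pure dimension. A \emph{chart} $(Y,\psi)$ of $U$ consists of a smooth affine $K$-scheme $Y$ of that dimension, a function $\psi=\max_i\{\log|y_i|+c_i\}$ with $y_1,\dots,y_k$ generating $K[Y]$, and an isomorphism from an open neighbourhood of the compact set $\{\psi\le0\}\subseteq Y^{\an}$ onto an open subset of $U$.

Every $x\in U$ has charts with $\psi(x)<0$ and $\{\psi\le0\}$ arbitrarily small. Indeed, $U$ is \'etale near $x$ over an affine space. If $x'$ is the image of $x$, Krasner's lemma realizes $\mathcal H(x)/\mathcal H(x')$ on an algebraic \'etale neighbourhood, and this extension determines the germ $(U,x)$ \cite[Theorem~3.4.1]{Ber93}. A basis of neighbourhoods of $x$ is then given by inequalities $|f_i|<s_i$, $|g_j|>t_j>0$, and it remains to invert the $g_j$.

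Let $\ol Y\subseteq\mathbf P^k$ be the closure of $Y$. It is geometrically reduced. We identify metrics on $\mathcal O_{\ol Y}(A)$ with their potentials on $Y^{\an}$ in the standard frame.

\begin{lemma}\label{lem:extension}
Let $(Y,\psi)$ be a chart, let $M,c>0$, and fix an integer $A\ge(2M+1)/c$. Let $u$ be psh near $\{\psi\le0\}$, with $|u|\le M$ on this set. Put
\[
 \tilde u\coloneqq\max\{u,\,A\psi+M+1\}\ \text{ on }\{\psi\le0\},\qquad \tilde u\coloneqq A\psi+M+1\ \text{ on }\{\psi>0\}.
\]
Then $\tilde u$ defines a semipositive metric on $\mathcal O_{\ol Y}(A)$, and $\tilde u=u$ on $\{\psi\le-c\}$. In particular, $u$ is a uniform limit on $\{\psi\le-c\}$ of FS functions on $Y$.
\end{lemma}

\begin{proof}
The function $A\psi+M+1$ is at most $-M$ on $\{\psi\le-c\}$ and at least $M$ on $\{\psi\ge-1/A\}$. So $\tilde u$ is psh on $Y^{\an}$, and it agrees with an FS metric near $\ol Y^{\an}\setminus Y^{\an}$. Apply Proposition~\ref{prop:localglobal}.
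\end{proof}

Since the set $\{\psi\le-c\}$ does not depend on $u$, a locally uniform limit of psh functions on a smooth space is psh.

\subsection{The Monge--Amp\`ere operator}

FS functions are uniform limits of regularized maxima, which are smooth psh functions in the sense of \cite{CLD}. By Lemma~\ref{lem:extension}, the products of \cite[\S5.6]{CLD} are therefore defined for our psh functions.

\begin{proposition}\label{prop:MA}
Let $u,v$ be psh on a smooth space of pure dimension $n$.
\begin{enumerate}
\item The operator $\MA$ commutes with restriction to open sets, and sends locally uniformly convergent sequences to weakly convergent ones.
\item $\MA(u+v)\ge\MA(u)+\MA(v)$, and $\MA(\lambda u+c)=\lambda^n\MA(u)$ for $\lambda\ge0$ and $c\in\R$.
\item If $u=v$ outside a compact set $S$, then $\MA(u)(S)=\MA(v)(S)$.
\item For a complete extension $F/K$, the measure $\MA(u_F)$ pushes forward to $\MA(u)$.
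\item If $u$ is convex PL, then $\MA(u)$ has locally finite support.
\item On $\A^{n,\an}$, let $\|\zeta\|\coloneqq\max_i|\zeta_i|$ and let $\xi_t$ be the Gauss point of $\{\|\zeta\|\le e^{-t}\}$. If $\chi\colon\R\to\R$ is convex and constant near $-\infty$, then $\MA(\chi(\log\|\zeta\|))$ is the image of $d\bigl((\chi')^n\bigr)$ under $s\mapsto\xi_{-s}$.
\end{enumerate}
\end{proposition}

Parts (1) and (2) follow from \cite[\S5.6]{CLD}. For (3), take a smooth compactly supported $\theta$ equal to $1$ near $S$. By the definition of the products, $\int\theta\,(\MA(u)-\MA(v))$ is a sum of terms $\int(u-v)\,dd^c\theta\wedge T$, all of which vanish. Parts (4) and (5) reduce by Lemma~\ref{lem:extension} to the corresponding facts for semipositive metrics and model metrics \cite[\S8.1]{BE}, \cite[\S1]{BGM}. Part (6) is a case of the comparison with the real operator \cite[\S5.7]{CLD}, \cite{Vil}.

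We also need two global facts. Let $(Z,L)$ be as above, with $\dim Z=n$. First, the energy
\begin{equation}\label{eq:energy}
 E(\phi,\phi')\coloneqq\frac1{n+1}\sum_{j=0}^n\int(\phi-\phi')\,(dd^c\phi)^j\wedge(dd^c\phi')^{n-j}
\end{equation}
of semipositive metrics satisfies $E(\phi,\phi'')=E(\phi,\phi')+E(\phi',\phi'')$ \cite[\S1]{BGM}. Second, let $\operatorname{vol}(L,\phi,\phi')$ be the limit of $n!\,m^{-n-1}\log(\det\|\cdot\|_{m\phi'}/\det\|\cdot\|_{m\phi})$, formed with the sup norms on $H^0(Z,mL)$. For $\phi$ semipositive and $f$ continuous, \cite[Theorem~A]{BGM} states that
\begin{equation}\label{eq:BGM}
 \frac d{dt}\Big|_{t=0}\operatorname{vol}(L,\phi+tf,\phi)=\int f\,(dd^c\phi)^n .
\end{equation}
Both facts hold over every $K$, without any assumption on envelopes.

\subsection{Balls and thick points}

The ball $B(x,r)$ is the second projection of the fibre over $x$ of $\Gamma_r\coloneqq\{|z-z'|\le r\}\subseteq X\times_KX$. Equivalently, it is the image of $\{|z-a|\le r\}\subseteq X_F$, for any $a\in X(F)$ over $x$. The first projection $\Gamma_r\to X$ is topologically proper. Hence balls are compact, and $x\mapsto\sup_{B(x,r)}u$ is upper semicontinuous for $u\in\cK$, so that $\omega_\mu$ is well defined.

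The sets $\Gamma_r$ decrease to the diagonal as $r\downarrow0$. Let $S$ be compact and let $f$ be continuous on an open neighbourhood $U$ of $S$. By compactness, the balls $B(x,r)$ with $x\in S$ lie in $U$ for small $r$, and the oscillation of $f$ on them tends to $0$ uniformly in $x$.

We write $X_r\coloneqq\{x\in X:B(x,r)=\{x\}\}$ for the set of \emph{$r$-thick} points. It grows as $r$ decreases. A point is \emph{thick} if it lies in some $X_r$.

\section{Comparison principles}

In this section $U\Subset X$ is open, and $u,v\in\cP(\ol U)$ satisfy $u\ge v$ on $\partial U$.

\begin{proposition}\label{prop:comparison}
We have $\MA(v)(\{u<v\})\le\MA(u)(\{u<v\})$.
\end{proposition}

\begin{proof}
Let $\eps>0$. The function $\max\{u,v-\eps\}$ equals $v-\eps$ on the open set $\{u<v-\eps\}$, and equals $u$ outside the compact set $\{u\le v-\eps\}\subseteq U$. Proposition~\ref{prop:MA}(1),(3) gives $\MA(v)(\{u<v-\eps\})\le\MA(u)(\{u\le v-\eps\})$. Let $\eps\downarrow0$.
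\end{proof}

The next estimate plays the role of Alexandrov's maximum principle.

\begin{lemma}\label{lem:Alex}
If $B(x,r)\subseteq U$, then
\[
 \min_{B(x,r)}(v-u)\le\log(1/r)\cdot\MA(u)(\{u<v\})^{1/n}.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:MA}(4), we may extend scalars and rescale the coordinates, so that $x=a$ is a rational point and all $R_i$ equal $1$. Put $B\coloneqq\{|z-a|\le r\}\subseteq X$ and $w_s\coloneqq\log\max\{|z-a|,s\}$.

We claim that $\MA(w_r)(B)\ge1$. The tangent space at $a$ projects isometrically onto $n$ of the coordinates, namely those of a maximal Pl\"ucker coordinate. Near $a$, the space $X$ is thus a graph over a polydisc in these coordinates, and $|z-a|$ is computed by them alone. For small $s<r$, Proposition~\ref{prop:MA}(6) shows that $\MA(w_s)$ has an atom of mass $1$ in $B$. Since $w_s=w_r$ outside $B$, the claim follows from Proposition~\ref{prop:MA}(3).

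Now let $0<\lambda<\min_B(v-u)/\log(1/r)$; if there is no such $\lambda$, there is nothing to prove. As $\log r\le w_r\le0$, the set $G\coloneqq\{u<v+\lambda w_r\}$ satisfies $B\subseteq G\subseteq\{u<v\}$. Proposition~\ref{prop:comparison} gives
\[
 \lambda^n\le\MA(v+\lambda w_r)(G)\le\MA(u)(\{u<v\}).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:domination}
Each of the following conditions implies $u\ge v$ on $U$:
\begin{enumerate}
\item $\MA(u)(\{u<v\})=0$;
\item $\MA(u)\le\MA(v)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) If the open set $\{u<v\}$ were nonempty, it would contain a ball, contrary to Lemma~\ref{lem:Alex}.

(2) Suppose that $G\coloneqq\{u<v-2\delta\}$ is nonempty for some $\delta>0$. By density, there are FS functions $p,q$ such that $\{q<p\}\cap\ol U$ is a nonempty subset of $G$. Part (1), applied to $q$ and $p$, gives $\MA(q)(G)>0$. After scaling and translating $q$, we may assume that $-\delta\le q\le0$ on $\ol U$. Then $G'\coloneqq\{u<v-\delta+q\}$ satisfies $G\subseteq G'\Subset U$, and
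\[
 \MA(v)(G')+\MA(q)(G')\le\MA(u)(G')\le\MA(v)(G')<\infty
\]
by Proposition~\ref{prop:comparison}. This is a contradiction.
\end{proof}

We refer to (1) as the \emph{domination principle}. Taking $u$ constant shows that $\partial U\ne\varnothing$ when $U\neq\varnothing$, and that $v\le\max_{\partial U}v$. Part (2) gives the uniqueness in Theorem~\ref{thm:main}.

\section{Envelopes and regularization}

\subsection{Uniform convergence at thick points}

\begin{theorem}\label{thm:uniform}
Let $\cF$ be a nonempty family of psh functions on an open set $U\subseteq X$, bounded above and stable under finite maxima. Let $S\subseteq U$ be compact, $0<r<1$ and $\eps>0$. Then some $u\in\cF$ satisfies $\sup\cF\le u+\eps$ on $S\cap X_r$.
\end{theorem}

\begin{proof}
By compactness and stability under maxima, we may assume that $S\subseteq\{\psi\le-c\}$ for a chart $(Y,\psi)$ of $U$ and some $c>0$. If the assertion fails, there are an increasing sequence $(u_j)$ in $\cF$ and points $x_j\in S\cap X_r$ with $u_{j+1}(x_j)>u_j(x_j)+\eps$.

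Choose $M$ with $|u_j|\le M$ on $\{\psi\le0\}$ for all $j$. Lemma~\ref{lem:extension} gives an increasing sequence of semipositive metrics $\tilde u_j$ on one line bundle $L$, with $\tilde u_j\le\tilde u_1+2M$. All terms of \eqref{eq:energy} are nonnegative for $E(\tilde u_{j+1},\tilde u_j)$, so for every $k$
\begin{equation}\label{eq:sum}
 \sum_{j<k}\int(\tilde u_{j+1}-\tilde u_j)\,(dd^c\tilde u_j)^n\le(n+1)E(\tilde u_k,\tilde u_1)\le2(n+1)M\,(L^n).
\end{equation}
On the other hand, the $\tilde u_j$ coincide on $\{\psi=0\}$. Apply Lemma~\ref{lem:Alex} on $\{\psi<0\}$ to $\tilde u_j$ and $\tilde u_{j+1}-\eps/2$, with the ball $B(x_j,r)=\{x_j\}$. We get
\[
 \MA(\tilde u_j)\bigl(\{\tilde u_{j+1}-\tilde u_j>\eps/2\}\bigr)\ge\Bigl(\frac{\eps}{2\log(1/r)}\Bigr)^n .
\]
The summands in \eqref{eq:sum} are thus bounded below by a positive constant, which is impossible.
\end{proof}

\subsection{Generic translations}

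On affine space, the map $\sigma_r$ below is translation by the Gauss point of $\{|t|\le r\}$ in the sense of \cite[\S5.2]{Ber90}.

\begin{proposition}\label{prop:sigma}
There are $C\ge1$ and, for all small $r>0$, continuous maps $\sigma_r\colon\ol\Omega\to X$ with the following properties.
\begin{enumerate}
\item $\sigma_r(x)\in B(x,Cr)$.
\item $\sigma_r(x)\in X_{r/C}$.
\item Let $u$ be psh on $\Omega$, and let $\Omega'\subseteq\Omega$ be an open set with $B(x,Cr)\subseteq\Omega$ for all $x\in\Omega'$. Then $u\circ\sigma_r$ is psh on $\Omega'$, and $u\circ\sigma_r\ge u$ there.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a local addition.} Choose $s<s'<1$ with $\ol\Omega\subseteq\{|z|<s\}$. Put $V\coloneqq X\cap\{|z|\le s\}$ and $W\coloneqq X\cap\{|z|<s'\}$. On the affinoid $X\cap\{|z|\le s'\}$, the tangent bundle is a direct summand of the trivial bundle of rank $N$. Let $\pi$ be a matrix of analytic functions projecting onto it, and consider
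\[
 \Phi\colon W\times_KW\to TW,\qquad(a,b)\mapsto\bigl(a,\pi(a)(b-a)\bigr).
\]
This morphism is \'etale along the diagonal and maps it isomorphically onto the zero section. By \cite[Theorem~3.4.1]{Ber93} it is a local isomorphism there. By compactness, it is an open immersion near $\{a\in V,\ |b-a|\le\delta\}$ for some $0<\delta<s$. For small $\delta'>0$, the equation $\Phi(a,e(a,t))=(a,\pi(a)t)$ then defines a morphism
\[
 e\colon V\times_K\{|t|\le\delta'\}\to X\qquad\text{with}\qquad|e(a,t)-a|\le\delta,\quad e(a,0)=a .
\]
Fix $C$ larger than $1$, $\delta/\delta'$ and the operator norms of $\pi$ on $V$. The Schwarz lemma gives $|e(a,t)-a|\le C|t|$.

Let $r\le\delta/C$. Write $(x,\eta_r)$ for the Gauss point of the polydisc $\{|t|\le r\}$ over $\mathcal H(x)$, which depends continuously on $x$. Put $\sigma_r(x)\coloneqq e(x,\eta_r)$. Then (1) holds.

\emph{Step 2: thickness.} Let $b,b'\in X(F)$, with $b$ over $\sigma_r(x)$ and $|b'-b|\le r/C$. After enlarging $F$, we have $b=e(a,t)$ for an $F$-point $(a,t)$ over $(x,\eta_r)$. Put $t'\coloneqq t+\pi(a)(b'-b)$. Since $|t'-t|<r$, every nonzero polynomial $P$ over $\mathcal H(x)$ satisfies $|P(t')-P(t)|<|P(t)|$. So $(a,t')$ also lies over $(x,\eta_r)$. Moreover $\pi(a)t'=\pi(a)(b'-a)$ and $|b'-a|\le\delta$, so $b'=e(a,t')$. Hence $b'$ lies over $\sigma_r(x)$, which proves (2).

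\emph{Step 3: plurisubharmonicity.} Let $x\in\Omega'$. The function $u\circ e$ is psh near the polydisc $\{|t|\le r\}$ over $x$. By compactness it is psh near $\{\psi\le0\}\times_K\{|t|\le r'\}$, for some $r'>r$ and some chart $(Y,\psi)$ of $\Omega'$ with $\psi(x)<0$. Apply Lemma~\ref{lem:extension} to the chart $(Y\times\A^N,\max\{\psi,\log(|t|/r')\})$. For small $c>0$, it shows that $u\circ e$ is a uniform limit of FS functions on $\{\psi\le-c\}\times_K\{|t|\le r\}$.

For $f=\sum_\alpha f_\alpha t^\alpha\in K[Y][t]$ we have
\[
 |f(y,\eta_r)|=\max_\alpha|f_\alpha(y)|\,r^{|\alpha|}R^\alpha\ge|f(y,0)| .
\]
Thus, for an FS function $h$, the function $h(\cdot,\eta_r)$ is FS on $Y$ and dominates $h(\cdot,0)$. Passing to the limit gives (3) near $x$.
\end{proof}

\subsection{Maximal functions}

The next lemma is a local form of the orthogonality property of \cite{BGM}.

\begin{lemma}\label{lem:bump}
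Let $u$ be psh on an open set $U\subseteq X$, with $\MA(u)\ne0$. There is a psh function $v\ge u$ on $U$ such that $v\ne u$ and $v=u$ outside a compact subset of $U$.
\end{lemma}

\begin{proof}
Choose a chart of $U$, a number $c>0$, and a continuous $f\ge0$ with compact support in $\{\psi<-c\}$, such that $\int f\MA(u)>0$. Let $\tilde u$ be as in Lemma~\ref{lem:extension}. By \eqref{eq:BGM}, the sup norms of $m(\tilde u+tf)$ and $m\tilde u$ differ for some $t>0$ and $m\ge1$. So some section $s$ satisfies $\|s\|_{m(\tilde u+tf)}<\|s\|_{m\tilde u}$.

View $s$ as an element of $K[Y]$, and put $h\coloneqq m^{-1}\log\bigl(|s|/\|s\|_{m(\tilde u+tf)}\bigr)$. Then $h\le\tilde u+tf$ everywhere, and $h>\tilde u$ at some point of the support of $f$. Take $v\coloneqq\max\{u,h\}$ on $\{\psi<-c\}$ and $v\coloneqq u$ elsewhere.
\end{proof}

\section{The atomic case}

In this and the next two sections, $\Omega$ is hyperconvex with defining function $\rho$, and $g=\varphi|_{\partial\Omega}$ with $\varphi\in\cP(\ol\Omega)$. Let $T\subseteq\Omega$ be a finite set of thick points, possibly empty. For $c\in\R^T$ put
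\[
 \cF_c\coloneqq\{u\in\cP(\ol\Omega):u\le g\text{ on }\partial\Omega,\ u(x)\le c_x\text{ for }x\in T\},\qquad P_c\coloneqq\sup\cF_c .
\]

\begin{proposition}\label{prop:Perron}
The function $P_c$ belongs to $\cF_c$ and equals $g$ on $\partial\Omega$. Its Monge--Amp\`ere measure is carried by $\{x\in T:P_c(x)=c_x\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: barriers.} For large $A$, the function $\varphi'\coloneqq\varphi+A\rho$ lies in $\cF_c$. In particular $P_c=g$ on $\partial\Omega$.

Fix $\eps>0$, and choose FS functions $p,q$ with $|\varphi-(p-q)|\le\eps/3$ on $\ol\Omega$. The support of $\MA(p)$ meets $\Omega$ in a finite set, on which $\rho<0$. Every $u\in\cF_c$ is bounded above by $\max g$. Hence there is $A'>0$ such that, for all $u\in\cF_c$, the inequality
\[
 u+q-\eps/3+A'\rho\le p
\]
holds on that finite set. It also holds on $\partial\Omega$, hence on $\Omega$ by the domination principle. Thus $P_c\le\varphi'+2\eps/3-(A+A')\rho$. It follows that $P_c\le\varphi'+\eps$ outside a compact set $S\subseteq\Omega$, which we take to contain $T$.

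\emph{Step 2: continuity.} Choose an open set $\Omega'$ with $S\subseteq\Omega'\Subset\Omega$. Take $r$ so small that $T\subseteq X_{Cr}$ and that the balls $B(x,Cr)$ with $x\in\ol{\Omega'}$ lie in $\Omega$. We also require that, for $x\in\partial\Omega'$, the ball $B(x,Cr)$ avoids $S$ and $\varphi'$ oscillates by at most $\eps$ on it.

The set $\sigma_r(\ol{\Omega'})$ is a compact subset of $\Omega\cap X_{r/C}$. By Theorem~\ref{thm:uniform}, some $u\in\cF_c$ satisfies $P_c\le u+\eps$ on it. Put
\[
 v\coloneqq\max\{u\circ\sigma_r-3\eps,\ \varphi'\}\ \text{ on }\Omega',\qquad v\coloneqq\varphi'\ \text{ on }\ol\Omega\setminus\Omega'.
\]
On $\partial\Omega'$ we have $u\circ\sigma_r\le\varphi'+2\eps$, so $v=\varphi'$ near $\partial\Omega'$. Hence $v\in\cP(\ol\Omega)$ by Proposition~\ref{prop:sigma}(3). Since $\sigma_r$ fixes the points of $T$, we have $v\in\cF_c$.

The same proposition gives $P_c\le P_c\circ\sigma_r\le u\circ\sigma_r+\eps$ on $\Omega'$. Together with Step~1, this yields $v\le P_c\le v+4\eps$ on $\ol\Omega$. So $P_c$ is a uniform limit of members of $\cF_c$, and belongs to $\cF_c$.

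\emph{Step 3: the measure.} Suppose that $\MA(P_c)\ne0$ on $U\coloneqq\Omega\setminus\{x\in T:P_c(x)=c_x\}$. Let $v$ be given by Lemma~\ref{lem:bump} on $U$, extended by $P_c$. Then $(1-s)P_c+sv\in\cF_c$ for small $s>0$, and this function exceeds $P_c$ somewhere. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:atomic}
Let $\mu$ be carried by a finite set $T\subseteq\Omega\cap X_r$. Then \eqref{eq:DP} has a solution $u$, and
\begin{equation}\label{eq:bound}
 \varphi-\log(1/r)\,\mu(\Omega)^{1/n}\le u\le\max g .
\end{equation}
\end{theorem}

\begin{proof}
Every $u\in\cP(\ol\Omega)$ with boundary values $g$ and $\MA(u)\le\mu$ satisfies \eqref{eq:bound}. Indeed, the lower bound holds on $T$ by Lemma~\ref{lem:Alex}, hence everywhere by domination. Consider
\[
 \mathcal C\coloneqq\{c\in\R^T:P_c|_T=c,\ \MA(P_c)\le\mu\}.
\]
This set is bounded by \eqref{eq:bound}, and closed because $|P_c-P_{c'}|\le\max_x|c_x-c'_x|$. It is nonempty: it contains the restriction to $T$ of the envelope with no interior constraint, whose measure is zero by Proposition~\ref{prop:Perron}. Choose $c\in\mathcal C$ minimizing $\sum_xc_x$.

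Suppose that $\MA(P_c)(\{x\})<\mu(\{x\})$ for some $x\in T$. Obtain $c'$ from $c$ by decreasing $c_x$ slightly, and put $P'\coloneqq P_{c'}\le P_c$. By continuity of $\MA$, we still have $\MA(P')(\{x\})<\mu(\{x\})$. Let $y\in T\setminus\{x\}$. If $P'(y)<c_y$, then $\MA(P')(\{y\})=0$. If $P'(y)=c_y$, then the functions $\max\{P'+\eps,P_c\}$ equal $P'+\eps$ near $y$ and tend uniformly to $P_c$ as $\eps\downarrow0$. In this case $\MA(P')(\{y\})\le\MA(P_c)(\{y\})$.

Hence $\MA(P')\le\mu$. The vector $c''\coloneqq P'|_T\le c'$ satisfies $P_{c''}=P'$, so it belongs to $\mathcal C$. This contradicts minimality. Therefore $\MA(P_c)=\mu$.
\end{proof}

\section{Measures on thick points}

Call a measure \emph{thick} if it is carried by a compact subset of $\Omega\cap X_r$ for some $r$. For a finite signed measure $\lambda$ on $\Omega$, put
\[
 \|\lambda\|\coloneqq\sup_{u\in\cK}\Bigl|\int u\,d\lambda\Bigr| .
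\]
If $u$ is psh on $\Omega$ and $|u|\le M$, then $|\int u\,d\lambda|\le3M\|\lambda\|$. By the density of differences of FS functions, convergence of positive measures in this norm implies weak convergence.

\begin{lemma}\label{lem:stability}
Let $u,v\in\cP(\ol\Omega)$ agree on $\partial\Omega$, with $|u|,|v|\le M$, and suppose that $\mu\coloneqq\MA(u)$ and $\nu\coloneqq\MA(v)$ are finite. For every $\delta>0$,
\[
 |u-v|\le\delta+6M\Bigl(\frac{\log(1/r)}\delta\Bigr)^n\|\mu-\nu\|\qquad\text{on }\Omega\cap X_r .
\]
\end{lemma}

\begin{proof}
Let $x\in\Omega\cap X_r$ and $\ell\coloneqq\log(1/r)$. By Theorem~\ref{thm:atomic}, there is $G\in\cP(\ol\Omega)$ with zero boundary values such that $-\ell\le G\le0$ and $\MA(G)$ is the unit mass at $x$. Put $h\coloneqq\max\{v+\delta G/\ell,u\}-u$. For $s>0$, Proposition~\ref{prop:comparison} applied to $u$ and $v+\delta G/\ell-s$ gives
\[
 \nu(\{h>s\})+(\delta/\ell)^n\MA(G)(\{h>s\})\le\mu(\{h>s\}).
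\]
Integrating in $s$, we get $(\delta/\ell)^nh(x)\le\int h\,d(\mu-\nu)\le6M\|\mu-\nu\|$. Since $h(x)\ge v(x)-u(x)-\delta$, the lemma follows by symmetry.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $\mu$ be carried by a compact set $S\subseteq\Omega\cap X_r$. There are measures $\mu_j$ carried by finite subsets of $S$ with $\mu_j(\Omega)\le\mu(\Omega)$ and $\|\mu_j-\mu\|\to0$.
\end{lemma}

\begin{proof}
Fix $\eps>0$. Call a subset of $\Omega$ \emph{small} if every $u\in\cK$ oscillates by at most $2\eps$ on it.

\emph{Step 1: fragmentation.} We show that every nonempty compact $S'\subseteq S$ has a nonempty relatively open small subset. This is fragmentability in the sense of \cite{Nam}. For $x\in S'$, put $D_x\coloneqq\sup_{u\in\cK}(u-u(x))$. This function vanishes at $x$, and it is continuous on $S'$ by Theorem~\ref{thm:uniform}.

Suppose the claim is false, and start from any $x_1\in S'$. Given $x_j$, the neighbourhood $O_j\coloneqq\{y\in S':D_{x_j}(y)<2^{-j}\eps\}$ of $x_j$ is not small. So there are $u_j\in\cK$ and $x_{j+1}\in O_j$ with $|u_j(x_j)-u_j(x_{j+1})|>\eps$. By the definition of $O_j$, the difference $u_j(x_j)-u_j(x_{j+1})$ is positive. The functions $v_i\coloneqq u_i-u_i(x_{i+1})$ then satisfy
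\[
 v_j(x_j)>\eps,\qquad v_i(x_j)\le\sum_{i<k<j}D_{x_k}(x_{k+1})\le\eps/2\quad(i<j).
\]
This contradicts Theorem~\ref{thm:uniform} for the family of finite maxima of the $v_i$.

\emph{Step 2: exhaustion.} Consider the relatively open subsets of $S$ that are covered, up to a $\mu$-null set, by countably many small Borel sets. By inner regularity, their union $G$ has the same property. If $G\ne S$, Step~1 applied to $S\setminus G$ produces a strictly larger such set. Hence $G=S$.

There are thus finitely many disjoint nonempty small Borel sets $E_i\subseteq S$ with $\mu(S\setminus\bigcup_iE_i)<\eps$. For any $x_i\in E_i$, the measure $\mu'\coloneqq\sum_i\mu(E_i)\delta_{x_i}$ satisfies $\|\mu'-\mu\|\le2\eps\mu(\Omega)+\eps$.
\end{proof}

\begin{theorem}\label{thm:thick}
Problem \eqref{eq:DP} has a solution for every thick measure $\mu$.
\end{theorem}

\begin{proof}
Take $S$ and $\mu_j$ as in Lemma~\ref{lem:approx}, and let $u_j$ be the solution for $\mu_j$. The $u_j$ are uniformly bounded by \eqref{eq:bound}, so they are uniformly Cauchy on $S$ by Lemma~\ref{lem:stability}. Their measures are carried by $S$, so the domination principle gives $\sup_\Omega|u_j-u_k|\le\sup_S|u_j-u_k|$. The uniform limit of $(u_j)$ is a solution for $\mu$.
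\end{proof}

\section{The Dini condition and general measures}

Let $\mu$ satisfy \eqref{eq:Dini}. Put $m(t)\coloneqq2\omega_\mu(e^{-t/2})$ for $t>0$. This function is nonincreasing, and $\int_0^\infty m(t)^{1/n}\,dt=2^{1+1/n}I(\mu)$. Let $\mathcal W$ be the set of $w\in\cP(\ol\Omega)$ with zero boundary values and $\MA(w)(\Omega)\le1$. We say that a measure $\nu$ is \emph{$m$-bounded} if
\[
 \nu(\{w<-t\})\le m(t)\qquad\text{for all }w\in\mathcal W,\ t>0 .
\]

\begin{lemma}\label{lem:tail}
The measure $\mu$ is $m$-bounded.
\end{lemma}

\begin{proof}
Let $w\in\mathcal W$. Put $r\coloneqq e^{-t/2}$ and $u\coloneqq\max\{w/t,-1\}\in\cK$. If $B(x,r)\subseteq\Omega$, then Lemma~\ref{lem:Alex} gives $\max_{B(x,r)}w\ge-t/2$. Otherwise $\sup_{B(x,r)}u=0$. In both cases $\sup_{B(x,r)}u-u(x)\ge1/2$ whenever $w(x)<-t$. Integrate against $\mu$.
\end{proof}

Put
\[
 \Theta(a)\coloneqq\frac1{1-2^{-1/n}}\int_0^\infty\min\{a,2m(t)\}^{1/n}\,dt\qquad(a\ge0).
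\]
Then $\Theta$ is nondecreasing and $\Theta\le C_nI(\mu)$ for a constant $C_n$. By dominated convergence, $\Theta(a)\to0$ as $a\to0$.

\begin{lemma}\label{lem:Linfty}
Let $u,v\in\cP(\ol\Omega)$ with $u\ge v$ on $\partial\Omega$. If $\nu\coloneqq\MA(u)$ is thick and $m$-bounded, then $v-u\le\Theta\bigl(\nu(\{u<v\})\bigr)$.
\end{lemma}

\begin{proof}
Put $E_s\coloneqq\{u<v-s\}$ and $a_k\coloneqq2^{-k}\nu(E_0)$. By domination we may assume that $a_0>0$. Define
\[
 \tau_k\coloneqq\inf\{t>0:m(t)\le a_{k+1}\},\qquad s_0\coloneqq0,\qquad s_{k+1}\coloneqq s_k+a_k^{1/n}\tau_k .
\]
We prove by induction that $\nu(E_{s_k})\le a_k$. If this holds for $k$, Theorem~\ref{thm:thick} provides $w\in\mathcal W$ with $\MA(w)=a_k^{-1}\mathbf 1_{E_{s_k}}\nu$. Corollary~\ref{cor:domination}(2), applied on the open set $E_{s_k}$, gives $u\ge v-s_k+a_k^{1/n}w$ there. Hence $E_{s_{k+1}}\subseteq\{w<-\tau_k\}$, and
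\[
 \nu(E_{s_{k+1}})\le\lim_{t\downarrow\tau_k}\nu(\{w<-t\})\le a_{k+1}.
\]
Since $\tau_k$ is the length of $\{t>0:2m(t)>a_k\}$, we have
\[
 \lim_ks_k=\int_0^\infty\sum_{k:\,a_k<2m(t)}a_k^{1/n}\,dt\le\Theta(a_0).
\]
So $\nu(E_{\Theta(a_0)})=0$, and the domination principle concludes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: approximation.} Choose compact sets $S_j\subseteq\Omega$ with $\mu(\Omega\setminus S_j)\to0$. Choose $r_j\to0$ such that $B(x,Cr_j)\subseteq\Omega$ for all $x$ near $S_j$, and put
\[
 \mu_j\coloneqq(\sigma_{r_j})_*(\mathbf 1_{S_j}\mu).
\]
By Proposition~\ref{prop:sigma}, $\mu_j$ is thick, and every psh function $w$ on $\Omega$ satisfies $w(x)\le w(\sigma_{r_j}(x))\le\sup_{B(x,Cr_j)}w$ for $x\in S_j$. The first inequality and Lemma~\ref{lem:tail} show that $\mu_j$ is $m$-bounded. The two together give
\[
 \|\mu_j-\mu\|\le\omega_\mu(Cr_j)+\mu(\Omega\setminus S_j)\longrightarrow0 .
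\]
Theorem~\ref{thm:thick} gives solutions $u_j$ for $\mu_j$, $j\ge1$, and $u_0$ for the zero measure. By Corollary~\ref{cor:domination} and Lemma~\ref{lem:Linfty},
\begin{equation}\label{eq:final}
 0\le u_0-u_j\le C_nI(\mu).
\end{equation}
In particular $|u_j|\le M$ for some $M$ independent of $j$.

\emph{Step 2: convergence.} Put $b_{jk}\coloneqq\int(u_k-u_j)^+\,d\mu_j$. The integrand equals $\max\{u_k,u_j\}-u_j$, so for every $l$
\[
 b_{jk}\le\int(u_k-u_j)^+\,d\mu_l+6M\|\mu_j-\mu_l\| .
\]
Since $\mu_l$ is thick, the first term tends to $0$ as $j,k\to\infty$ by Lemma~\ref{lem:stability}. Thus $\limsup_{j,k}b_{jk}\le6M\|\mu-\mu_l\|$ for all $l$, and $b_{jk}\to0$.

For $\eps>0$, Lemma~\ref{lem:Linfty} applied to $u_j$ and $u_k-\eps$ gives
\[
 u_k-u_j\le\eps+\Theta(b_{jk}/\eps).
\]
Hence $(u_j)$ converges uniformly on $\ol\Omega$. Its limit solves \eqref{eq:DP}, and the estimate follows from \eqref{eq:final}. Uniqueness is Corollary~\ref{cor:domination}(2).
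\end{proof}

\section{Examples and sharpness}

The first three subsections prove Corollary~\ref{cor:main}.

\subsection{Strictly pseudoconvex domains}\label{sec:strict}

Let $\Omega$ be strictly pseudoconvex and $g\in C^0(\partial\Omega)$. Choose $f_j\in C^0(\ol\Omega)$ tending uniformly to $g$ on $\partial\Omega$, with $f_j+A_j\rho$ psh. Theorem~\ref{thm:main} solves the problem with $\mu=0$ and boundary values $f_j$. By Corollary~\ref{cor:domination} these solutions converge uniformly. So $g$ extends to a function in $\cP(\ol\Omega)$, and Theorem~\ref{thm:main} applies to $g$.

To construct such domains, assume that $K$ has a countable dense subfield. Let $(q_j)_{j\ge1}$ enumerate the FS functions on $X$ with coefficients in that subfield and rational constants. Their differences are dense in $C^0(S)$ for every compact $S$. Let $q_0$ be an FS function and $\delta>0$, with $\{q_0<-\delta\}\neq\varnothing$ and $\{q_0<\delta\}\Subset X$. Choose $\eps_j>0$ with $\sum_j\eps_j\sup_X|q_j|<\delta$, and put $\rho\coloneqq q_0+\sum_j\eps_jq_j$. Each function $q_i-q_j+\rho/\eps_j$ is psh. Hence $\{\rho<0\}$ is strictly pseudoconvex, and it lies between $\{q_0<-\delta\}$ and $\{q_0<\delta\}$.

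\subsection{Measures on skeleta}

If $\mu$ is carried by a subset of $X_r$, then $\omega_\mu$ vanishes on $(0,r]$, and $I(\mu)\le\log(1/r)\,\mu(\Omega)^{1/n}$. It therefore suffices to show that every skeleton in $\Omega$ lies in some $X_r$.

Let $S\subseteq\Omega$ be compact, and let $f=(f_1,\dots,f_n)$ be invertible functions near $S$ sending $S$ to monomial points. For small $r$, we have $|f_i(b)/f_i(a)-1|<1$ whenever $a$ lies over a point $x\in S$ and $|b-a|\le r$. Then $f(b)$ and $f(a)$ lie over the same monomial point, so $B(x,r)\subseteq f^{-1}(f(x))$. This fibre has dimension $0$ by Abhyankar's inequality, and is therefore discrete.

Now let $|b-a|\le r/C$, and let $e$ be as in the proof of Proposition~\ref{prop:sigma}. The disc $\lambda\mapsto e(a,\lambda(b-a))$, $|\lambda|\le1$, joins $a$ to $b$, and its image in $X$ is a connected subset of $B(x,r)$. So $b$ lies over $x$. Thus $S\subseteq X_{r/C}$.

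\subsection{Densities over local fields}

Let $K$ be a local field with valuation ring $K^\circ$. There is $\gamma>0$ such that balls of radius $s\le1$ in $K^\circ$ have normalized Haar measure at most $s^\gamma$. Each point of $\Omega\cap X(K)$ has a neighbourhood in $\Omega$ isomorphic to a polydisc $\{\|\zeta\|<3\}$. For $x\in(K^\circ)^n$ and small $r$, the ball $B(x,r)$ lies in $\{\|\zeta-x\|\le C'r\}$ for a constant $C'$, and $|\alpha|$ is bounded on $(K^\circ)^n$ by a multiple of Haar measure. We claim that
\begin{equation}\label{eq:Haar}
 \int_{(K^\circ)^n}\Bigl(\sup_{\|\zeta-x\|\le r}u-u(x)\Bigr)\,dx\le\frac{2n\,r^\gamma}{\gamma\log2}\qquad(u\in\cK,\ r\le1).
\end{equation}
By compactness of the support and H\"older's inequality, this gives $\omega_{f|\alpha|}(r)=O(r^{\gamma(1-1/p)})$, and hence \eqref{eq:Dini}.

By Lemma~\ref{lem:extension}, it suffices to prove \eqref{eq:Haar} for an FS function $u$ in $\zeta$ with oscillation at most $2$ on $\{\|\zeta\|\le2\}$. Let $u^{(i)}(x)$ be the value of $u$ at the Gauss point of the polydisc centred at $x$ with radius $r$ in the first $i$ variables and $0$ in the others. The integrand in \eqref{eq:Haar} is $\sum_i(u^{(i)}-u^{(i-1)})$.

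Fix all coordinates but $x_i$. There is an FS function $h$ of one variable, with oscillation at most $2$ on the disc $D(0,2)$, such that $u^{(i-1)}(x)=h(x_i)$ and $u^{(i)}(x)=\max_{D(x_i,r)}h$. Let $\nu$ be its Laplacian, a positive measure. The Poisson--Jensen formula \cite{BR} reads
\[
 \max_{D(x_i,s_2)}h-\max_{D(x_i,s_1)}h=\int_{s_1}^{s_2}\nu(D(x_i,s))\,\frac{ds}s .
\]
Taking $(s_1,s_2)=(1,2)$ gives $\nu(D(0,1))\le2/\log2$. By Fubini, $\int_{K^\circ}\nu(D(x_i,s))\,dx_i\le s^\gamma\nu(D(0,1))$ for $s\le1$. Taking $(s_1,s_2)=(0,r)$ and summing over $i$ proves \eqref{eq:Haar}.

\subsection{Necessity of the hypotheses}\label{sec:sharp}

Let $\Omega$ be connected. It contains a thick point $x$ by Proposition~\ref{prop:sigma}. A solution of \eqref{eq:DP} with $g=0$ and $\mu=\delta_x$ is nonpositive and nonconstant. By the local maximum principle \cite[Theorem~6.1]{GR}, a psh function is constant near a local maximum, so this solution is negative on $\Omega$. Hence the conclusion of Theorem~\ref{thm:main} forces $\Omega$ to be hyperconvex.

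\begin{proposition}
Let $\Omega=\{\|\zeta\|<1\}\subseteq\A^{n,\an}$, with all $R_i=2$, and let $\mu$ be a finite measure on the ray $\{\xi_t:t>0\}$. Put $M(t)\coloneqq\mu(\{\xi_s:s>t\})$. The following are equivalent:
\begin{enumerate}
\item problem \eqref{eq:DP} with $g=0$ has a solution;
\item $\int_0^\infty M(t)^{1/n}\,dt<\infty$;
\item $I(\mu)<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $u$ be a solution. For $\tau>0$, Proposition~\ref{prop:MA}(6) shows that
\[
 u_\tau\coloneqq-\int_0^{\min\{\tau,-\log\|\zeta\|\}}\bigl(M(t)-M(\tau)\bigr)^{1/n}\,dt
\]
is the solution for the restriction of $\mu$ to $\{\xi_s:s\le\tau\}$. By Corollary~\ref{cor:domination}(2), $u(0)\le u_\tau(0)$. Letting $\tau\to\infty$ gives $(1)\Rightarrow(2)$.

The point $\xi_s$ is $r$-thick when $2r<e^{-s}$. So $\omega_\mu(r)\le M(\log(1/3r))$ for $r<1/3$, which gives $(2)\Rightarrow(3)$. Finally, $(3)\Rightarrow(1)$ is Theorem~\ref{thm:main}.
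\end{proof}

\end{document}
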